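\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ktop}{K^{\mathrm{top}}}

\begin{document}

\title{The strong Novikov conjecture for orderable groups and PL groups, and nonrigidity of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the reduced Baum--Connes assembly map is split injective, with arbitrary separable coefficients, for every countable left-orderable group. The same holds for every countable group of homeomorphisms of the circle, and for every countable group of piecewise linear homeomorphisms of a compact polyhedron of any dimension. No discreteness assumption is made. The geometric content of the theorem is that none of these groups contains a sequence of weighted expanders. For orderable groups, we show that a limit of such expanders would be carried by countably many orbits of a Lie group, which reduces the question to linear groups. As an application, the nonrigidity theorems that Weinberger, Xie and Yu derived from the higher rho invariant hold unconditionally for manifolds with these fundamental groups.
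\end{abstract}

\section{Introduction}

Let $G$ be a countable group and $B$ a separable $G$-$C^*$-algebra. The Baum--Connes assembly map \cite{BCH} is a homomorphism
\[ \mu\colon \Ktop_*(G;B)\longrightarrow K_*(B\rtimes_r G). \]
For $B=\mathbb C$, it sends the $K$-homology class of an elliptic operator to its higher index. The strong Novikov conjecture for $G$ asserts that this map is injective. Secondary invariants depend on the same assertion. Weinberger, Xie and Yu \cite{WXY} proved that the higher rho invariant is additive on the structure group of a topological manifold, and deduced that structure groups are often very large. Their main applications carry a hypothesis on the fundamental group. It is either split injectivity of $\mu$, or an embedding condition that gives a partial injectivity. A torsion-free group for which $\mu$ is not rationally injective has now been constructed \cite{OAI}. It therefore matters to know which natural classes of groups satisfy the conjecture.

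The conjecture is known for groups that embed coarsely into Hilbert space \cite{Yu,STY}, and hence for linear groups \cite{GHW}. It is also known for groups that embed coarsely into a Banach space with Property (H) \cite{KY}. Transformation groups of compact manifolds are the natural next class. Connes \cite{Connes} treated the Gelfand--Fuks classes of diffeomorphism groups. Gong, Wu and Yu \cite{GWY}, Gong, Wu, Xie and Yu \cite{GWXY}, and Deng and Tian \cite{DT} treated groups of diffeomorphisms under discreteness assumptions, which say that derivatives grow along the group.

In this article we treat two classes of transformation groups with no smoothness or discreteness assumption. Our main result, Theorem \ref{thm:main}, is that \emph{$\mu$ is split injective for every $B$ if $G$ is left-orderable, if $G$ acts faithfully on the circle by homeomorphisms, or if $G$ acts faithfully on a compact polyhedron by piecewise linear (PL) homeomorphisms}. It also covers iterated extensions of such groups. To our knowledge, even the rational strong Novikov conjecture is not in the literature for any of these classes. We do not prove that these groups embed coarsely into Hilbert space, and we prove nothing about surjectivity of $\mu$.

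The main work is to show that these groups contain no weighted expanders. For orderable groups this is not a formal consequence of the order, since Bourgain and Yehudayoff \cite{BY} built expanders from partial monotone maps, using $SL_2(\R)$. Our proof shows that inside a group, a Lie group is the only possible source of expansion. A sequence of expanders converges, after a change of coordinate, to a random increasing function. We observe this function with a small noise, and then resample it given the observation. Lebesgue's differentiation theorem makes this procedure almost equivariant. Expansion then forces the law of the function to be quasi-invariant under many changes of coordinate. These form a locally compact group by the converse to Haar's theorem due to Weil and Mackey \cite{Mackey}, and this group is a Lie group. The theorem of Guentner, Higson and Weinberger \cite{GHW} then gives a contradiction. For PL groups we prove a separate principle: if expanders concentrate uniformly in each orbit of a faithful action, then they concentrate in the group, whatever the stabilizers are.

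To pass to $K$-theory we use the Bott periodicity theorem of Higson, Kasparov and Trout \cite{HKT,HK}. The idea of using a nonlinear Bott map goes back to Kasparov and Yu \cite{KY}. The duality between Lipschitz maps and Poincar\'e inequalities is in the spirit of Ostrovskii \cite{Ost} and Tessera \cite{Tes}. Lemma \ref{lem:prune} is a form of the standard pruning argument for expanders.

Section \ref{sec:prelim} sets up weighted expanders. Sections \ref{sec:pl} and \ref{sec:order} exclude them from PL groups and from orderable groups. Section \ref{sec:K} constructs the splitting of the assembly map. Section \ref{sec:nonrig} gives the applications to structure groups.

\section{Preliminaries}\label{sec:prelim}

In this section we define expanding measures and collect their elementary properties.

The letter $S$ denotes a finite symmetric subset of $G$ containing $e$. An \emph{edge} is a pair $\{x,sx\}$ with $e\neq s\in S$, and $\partial A$ is the set of edges with exactly one end in $A\subset G$. Measures on $G$ and on its edges are finitely supported. The norm of a measure is its total variation. If $\lambda$ is a measure on a standard Borel $G$-space, we write $\lambda^s=\lambda\wedge s^{-1}\lambda$, so that $s\lambda^s=\lambda^{s^{-1}}$. For $G$ acting on itself on the left, $m^s(x)=\min(m(x),m(sx))$.

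\begin{definition}
Let $C\ge1$. A probability measure $\lambda$ is \emph{$(S,C)$-expanding} if
\begin{equation}\label{eq:P}
\iint |f(z)-f(z')|\,d\lambda(z)\,d\lambda(z')\le C\sum_{s\in S}\int |f(sz)-f(z)|\,d\lambda^s(z)
\end{equation}
for all bounded real Borel functions $f$. The group $G$ is \emph{expander-free} if for each $(S,C)$ there is $\delta>0$ such that every $(S,C)$-expanding measure on $G$ has an atom of mass at least $\delta$.
\end{definition}

By the coarea formula, it suffices to check \eqref{eq:P} on indicator functions. The inequality extends to $\ell^1$-valued functions by summing over coordinates. It extends to measure-valued functions by taking finer and finer finite partitions, and to Hilbert space valued functions by averaging over Gaussian functionals. An expanding measure gives each invariant set mass $0$ or $1$. An expanding measure on $G$ has connected support, and its right translates are expanding.

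\begin{lemma}\label{lem:basic}
Let $m$ be an $(S,C)$-expanding measure on $G$.
\begin{enumerate}
\item[(1)] If $m(A)\ge\delta$, then $m(G\setminus S^tA)\le C|S|/(\delta t)$ for every integer $t\ge1$.
\item[(2)] Let $T$ be a finite symmetric subset of a group $H$. Suppose $\pi\colon\supp m\to H$ satisfies $\pi(sx)\in T\pi(x)$ whenever $s\in S$ and $x,sx\in\supp m$. Then $\pi_*m$ is $(T,C|S|)$-expanding.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply \eqref{eq:P} to the graph distance from $A$, truncated at $t$. For (2), fix $s\in S$, $\tau\in T$ and $h\in H$. The $m^s$-mass of the set of $x$ with $\pi(x)=h$ and $\pi(sx)=\tau h$ is at most $(\pi_*m)^\tau(h)$. Now apply \eqref{eq:P} to $f\circ\pi$.
\end{proof}

\begin{lemma}\label{lem:prune}
Let $p$ be a probability measure on $G$ and $\nu$ a measure on edges of mass at most $L$. Suppose that
\[ p(A)p(G\setminus A)\le\nu(\partial A)+\tfrac1{100}\qquad\text{for all }A\subset G. \]
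Put $w(x)=p(x)+\nu(\partial\{x\})$. Then there is $Y\subset\supp w$ with $p(Y)\ge0.92$ such that $w|_Y/w(Y)$ is $(S,100(1+2L))$-expanding.
\end{lemma}
\begin{proof}
Let $c=1/(100(1+2L))$, so that $c\,w(G)\le1/100$. Choose a maximal subset $Z\subset\supp w$ with $p(Z)\le3/4$ and $\nu(\partial Z)\le c\,w(Z)$. The hypothesis gives $p(Z)/4\le2/100$. Hence $Y=\supp w\setminus Z$ has $p(Y)\ge0.92$.

Split $Y$ into nonempty sets $A,A'$ with $p(A)\le1/2$. By maximality, $\nu(\partial(Z\cup A))>c\,w(Z\cup A)$. So the edges between $A$ and $A'$ have $\nu$-mass greater than $c\,w(A)$. Since $\nu(\{x,y\})\le\min(w(x),w(y))$, this gives \eqref{eq:P} for $1_A$ with constant $1/c$.
\end{proof}

\begin{corollary}\label{cor:prune}
For each $(S,C)$ there are $\varepsilon_0>0$ and $C'$ with the following property. If $m$ is $(S,C)$-expanding on $G$ and $m(A_0)\ge1-\varepsilon_0$, then there is an $(S,C')$-expanding measure $m'\le C'm$ whose support $Y$ satisfies $Y\subset A_0$ and $m(Y)\ge1/2$.
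\end{corollary}
\begin{proof}
Take $\varepsilon_0=1/(400C|S|)$ and $p=m|_{A_0}/m(A_0)$. Give each edge $\{x,y\}\subset A_0$ the mass $4C\min(m(x),m(y))$. The edges not contained in $A_0$ would receive total mass at most $1/100$ under the same rule. So \eqref{eq:P} implies the hypothesis of Lemma \ref{lem:prune}, with $L=4C|S|$ and $w\le(2+L)m$.
\end{proof}

\begin{lemma}\label{lem:coset}
Let $H_0\lhd H\le G$, with $H/H_0$ expander-free. For all $S$, $C$ and $\delta>0$ there is $\delta'>0$ with the following property. If $m$ is $(S,C)$-expanding on $G$ and $m(Hz)\ge\delta$, then some coset $H_0z'\subset Hz$ has mass at least $\delta'$.
\end{lemma}
\begin{proof}
We may take $z=e$. All constants below are independent of $m$. Choose $t$ with $m(S^tH)\ge1-\varepsilon_0$, and let $m'$ be given by Corollary \ref{cor:prune}. Write $S^tH=\bigsqcup_{g\in F}gH$ with $F$ finite, and put $\pi(gh)=hH_0$. Lemma \ref{lem:basic}(2) applies to $m'$, with $T$ the image of $F^{-1}SF\cap H$. So $\pi_*m'$ has an atom of definite mass. Hence some left coset $xH_0$ has definite $m$-mass.

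Choose $t'$ with $m(S^{t'}xH_0)\ge1-\delta/2$. This set is a union of at most $|S^{t'}|$ left cosets of $H_0$. Those contained in $H$ are also right cosets, and together they have mass at least $\delta/2$.
\end{proof}

\begin{proposition}\label{prop:perm}
The class of expander-free groups is closed under subgroups and extensions. It contains every group that embeds coarsely into Hilbert space, every countable linear group, and every countable subgroup of a connected Lie group.
\end{proposition}
\begin{proof}
The case of subgroups is clear. For an extension, push $m$ to the quotient. This gives a coset of the kernel with definite mass, and Lemma \ref{lem:coset} applies with $H_0=\{e\}$.

Let $f$ be a coarse embedding for a proper right-invariant metric. Then \eqref{eq:P} bounds the mean of $\|f(x)-f(y)\|$. So $xy^{-1}$ lies in a fixed finite set with probability at least $1/2$, which gives an atom of definite mass. Countable linear groups embed coarsely into Hilbert space \cite{GHW}, and so do countable abelian groups. Finally, the adjoint representation shows that a subgroup of a connected Lie group is a central extension of a linear group.
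\end{proof}

\section{Groups of PL homeomorphisms}\label{sec:pl}

In this section we show that concentration can be checked one orbit at a time, and apply this to PL actions.

\begin{proposition}\label{prop:orbit}
Let $G$ act faithfully on a set $\Omega$. Suppose that for each $(S,C)$ there is $\delta>0$ with the following property: for every $(S,C)$-expanding measure $m$ on $G$ and every $q\in\Omega$, there is $q'\in\Omega$ with $m\{x: xq=q'\}\ge\delta$. Then $G$ is expander-free.
\end{proposition}
\begin{proof}
Fix $(S,C)$. By Lemma \ref{lem:basic}(1) there is $t$, independent of $m$ and $q$, such that $m\{x:xq\in S^tq'\}\ge1-\varepsilon_0$. Partition $\Omega$ into finitely many \emph{types}: two points have the same type if they are fixed by the same elements of $S^{2t+1}$.

Let $U$ be a type and $\psi\colon U\to\Omega$ a map. Write $A_r(\psi)$ for the set of $x\in G$ such that $x\psi=g|_U$ for some $g\in S^r$. Call $\psi$ a \emph{chart} if $m(A_t(\psi))\ge1/2$.

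We claim that every $q$ lies in the image of a chart. Corollary \ref{cor:prune} gives a connected set $Y$ with $m(Y)\ge1/2$, and elements $g_x\in S^t$ with $xq=g_xq'$ for $x\in Y$. Let $U$ be the type of $q'$. If $x$ and $sx$ lie in $Y$, then $g_{sx}^{-1}sg_x\in S^{2t+1}$ fixes $q'$. It therefore fixes all of $U$, and so
\[ (sx)^{-1}g_{sx}|_U=x^{-1}g_x|_U. \]
Since $Y$ is connected, $\psi=x^{-1}g_x|_U$ does not depend on $x\in Y$. It is a chart, and $\psi(q')=q$.

Let $k$ be $|S^t|$ times the number of types. A given $x$ lies in $A_t(\psi)$ for at most $k$ maps $\psi$, so there are at most $2k$ charts. By Lemma \ref{lem:basic}(1), there is $r$ independent of $m$ such that the intersection of the sets $A_r(\psi)$, over all charts, has mass at least $1/2$. The action is faithful and the charts cover $\Omega$, so $x$ is determined by the maps $x\psi$. The intersection therefore has at most $|S^r|^{2k}$ elements, and one of them has definite mass.
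\end{proof}

\begin{theorem}\label{thm:pl}
Every countable group $G$ of PL homeomorphisms of a compact polyhedron $P$ is expander-free.
\end{theorem}
\begin{proof}
Triangulate $P$, and choose affine coordinates on each maximal simplex. Let $\Omega$ be the set of points $q$ such that, for every $g\in G$, the point $gq$ is interior to a maximal simplex and $g$ is affine near $q$. This set is invariant. It is dense by Baire's theorem, so $G$ acts faithfully on it.

For $q\in\Omega$, the germ of $g$ at $q$ is given in coordinates by an affine transformation $c(g,q)$. We regard it as an element of $GL_{\dim P+1}(\R)$. Then $c(sx,q)=c(s,xq)\,c(x,q)$, and each function $c(s,\cdot)$ takes finitely many values. By Lemma \ref{lem:basic}(2), the map $x\mapsto c(x,q)$ pushes an $(S,C)$-expanding measure to an expanding measure on a fixed countable linear group. The constants do not depend on $q$. This measure has an atom of definite mass by Proposition \ref{prop:perm}. The point $xq$ is determined by $c(x,q)$ and by the simplex that contains it. So Proposition \ref{prop:orbit} applies.
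\end{proof}

\begin{remark}
The proof does not use continuity across faces. It applies equally to groups of piecewise affine bijections with finitely many polyhedral pieces, taken modulo lower-dimensional sets. Examples are the Brin--Thompson groups $nV$ and countable groups of polytope exchanges.
\end{remark}

\section{Orderable groups}\label{sec:order}

In this section we prove that orderable groups are expander-free.

\subsection{Limits of expanding measures}

The following lemma transfers information from a limit measure back to the group.

\begin{lemma}\label{lem:limit}
Let $G$ act by homeomorphisms on a compact metric space $Z$. Let $m_n$ be $(S,C)$-expanding measures on $G$, and let $z_n\in Z$. Suppose that the images $m_nz_n$ of $m_n$ under $x\mapsto xz_n$ converge weakly to $\lambda$.
\begin{enumerate}
\item[(1)] The measure $\lambda$ is $(S,C)$-expanding.
\item[(2)] Let $E\subset Z$ be a Borel set with $\lambda(E)>0$ whose distinct translates are disjoint, and let $H$ be its stabilizer. Along a subsequence, there are cosets $Hy_n$ such that $(m_n|_{Hy_n})z_n\to\lambda|_E$.
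\end{enumerate}
\end{lemma}
\begin{proof}
Every limit point of $m_n^sz_n$ is bounded by both $\lambda$ and $s^{-1}\lambda$, hence by $\lambda^s$. This proves \eqref{eq:P} for continuous $f$. Both sides of \eqref{eq:P} are continuous on $L^1(\lambda)$, which proves (1).

For (2), note that $\lambda(GE)=1$ by (1). Define an equivariant map $F_0\colon GE\to\ell^1(G/H)$ by $F_0=\delta_{gH}$ on $gE$. Given $\varepsilon>0$, choose a continuous map $F\colon Z\to\ell^1(G/H)$ with $\int\|F-F_0\|\,d\lambda<\varepsilon$. Put $u_n(x)=x^{-1}F(xz_n)$. Then
\[ \limsup_n\int\|u_n(sx)-u_n(x)\|\,dm_n^s\le\int\|F(sz)-sF(z)\|\,d\lambda^s<2\varepsilon. \]
For large $n$, the mean distance from $u_n(x)$ to the set of Dirac masses is also less than $\varepsilon$. So \eqref{eq:P} gives $c_n\in G/H$ with
\[ \int\|F(xz_n)-\delta_{xc_n}\|\,dm_n(x)=\int\|u_n-\delta_{c_n}\|\,dm_n\le(2C|S|+1)\varepsilon. \]
The set $\{x:xc_n=H\}$ is a coset $Hy_n$. The $H$-coordinate of $F$ is a continuous function within $\varepsilon$ of $1_E$ in $L^1(\lambda)$. By the last inequality, its value at $xz_n$ is close to $1_{Hy_n}(x)$ in $L^1(m_n)$. Let $\varepsilon\to0$ and take a diagonal subsequence.
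\end{proof}

Let $\D$ be the Polish group of increasing homeomorphisms of $[0,1]$. Fix a countable subgroup $G\le\D$ and a sequence of $(S,C)$-expanding measures $m_n$ on $G$.

Let $Z$ be the space of nondecreasing functions $[0,1]\to[0,1]$, where two functions are identified if they agree off a countable set. It is compact in the $L^1$ metric. The group $\D$ acts continuously on $Z$ by composition, on both the left and the right. We use right-continuous representatives, and the conventions $\phi(0-)=0$ and $\phi(1+)=1$. Let $\E\subset Z$ be the Borel set of strictly increasing functions.

The pointwise average $\int x\,dm_n(x)$ belongs to $\D$. Let $h_n$ be its inverse. After passing to a subsequence, $m_nh_n$ converges to a measure $\lambda$ on $Z$. It is $(S,C)$-expanding, and $\int\phi\,d\lambda(\phi)=\mathrm{id}$.

\begin{lemma}\label{lem:nojump}
We have $\lambda(\E)=1$. For each fixed $q\in[0,1]$, almost no $\phi$ has a jump at $q$.
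\end{lemma}
\begin{proof}
The event that $\phi$ is constant on a given rational interval is $G$-invariant. It cannot have measure one, since the mean of $\phi$ is the identity. So it has measure zero. The mean size of the jump at $q$ is the jump of the identity map at $q$, which is zero.
\end{proof}

At this stage $\phi$ may still have jumps at random points. For $\phi\in\E$, let $\phi^\dagger(w)$ be the Lebesgue measure of $\{\phi\le w\}$. This is a continuous nondecreasing function, and
\[ \phi^\dagger\phi=\mathrm{id},\qquad(g\phi)^\dagger=\phi^\dagger g^{-1}\quad(g\in\D). \]
In particular, the right action of $\D$ on $\E$ is free. Also, $\phi^\dagger\phi'$ does not change when $\phi$ and $\phi'$ are translated on the left by the same element.

\subsection{An almost invariant coupling}

Write $\lambda^s=a_s\lambda$, with $0\le a_s\le1$. On a product space, we regard $a_s$ as a function of the first coordinate.

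\begin{proposition}\label{prop:coupling}
There are symmetric probability measures $\Lambda_j\ll\lambda\otimes\lambda$ on $\E\times\E$, with both marginals equal to $\lambda$, such that
\[ \|s(a_s\Lambda_j)-a_{s^{-1}}\Lambda_j\|\longrightarrow0\qquad\text{for every }s\in S. \]
\end{proposition}
\begin{proof}
Let $q_1,q_2,\dots$ be dense in $(0,1)$. Choose a $G$-quasi-invariant probability measure $\nu$ on $[0,1]$ that dominates Lebesgue measure and the law of each $\phi(q_i)$. A weighted sum of translates of these measures will do.

For $\phi\in\E$ and small $r>0$, let $\kappa_{i,r}(\phi)$ be the normalized restriction of $\nu$ to the open interval $J=(\phi(q_i-r),\phi(q_i+r))$. This interval contains $\phi(q_i)$. By Lemma \ref{lem:nojump}, it almost surely shrinks to that point as $r\to0$.

Write $s^{-1}\nu=f\nu$, with $f>0$. Then $s^{-1}\kappa_{i,r}(s\phi)$ is the normalized restriction of $f\nu$ to the same interval $J$. On the line, Lebesgue's differentiation theorem holds for every finite measure and for uncentered intervals. That is, for $\nu$-almost every $w$,
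\[ \frac1{\nu(J)}\int_J|f-f(w)|\,d\nu\longrightarrow0\quad\text{as the open interval $J\ni w$ shrinks to $w$}. \]
Since $\nu$ dominates the law of $\phi(q_i)$, it follows that $\|\kappa_{i,r}(s\phi)-s\kappa_{i,r}(\phi)\|\to0$ almost surely. So we can choose $r_j\le1/j$ such that the measures $\kappa_j(\phi)=\bigotimes_{i\le j}\kappa_{i,r_j}(\phi)$ on $[0,1]^j$ satisfy
\[ \int\|\kappa_j(s\phi)-s\kappa_j(\phi)\|\,d\lambda(\phi)\le1/j\qquad(s\in S). \]
Put $\Pi_j(d\phi,dw)=\lambda(d\phi)\,\kappa_j(\phi)(dw)$. Then
\begin{equation}\label{eq:Pi}
\|s(a_s\Pi_j)-a_{s^{-1}}\Pi_j\|\le1/j.
\end{equation}

Let $\Pi$ be any finite measure on $\E\times[0,1]^j$. Let $\bar\Pi$ be its second marginal, and $\Pi_w$ its conditional probability measures on $\E$. Define
\[ \Pi^{[2]}=\int\Pi_w\otimes\Pi_w\,d\bar\Pi(w). \]
This operation is equivariant. It is also $3$-Lipschitz in total variation, because the map $\alpha\mapsto\alpha\otimes\alpha/\|\alpha\|$ on positive measures is $3$-Lipschitz. Set $\Lambda_j=\Pi_j^{[2]}$. It is symmetric with marginals $\lambda$. It is absolutely continuous with respect to $\lambda\otimes\lambda$ because $\Pi_j\ll\lambda\otimes\nu^{\otimes j}$.

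We claim that for every $a\in L^1(\lambda)$,
\begin{equation}\label{eq:dens}
\epsilon_j(a):=\int|a(\phi)-a(\phi')|\,d\Lambda_j\longrightarrow0.
\end{equation}
Suppose first that $a(\phi)=F(\phi(q_1),\dots,\phi(q_i))$ with $F$ continuous. Then $a(\phi)-F(w_1,\dots,w_i)$ tends to zero in $L^1(\Pi_j)$, which proves \eqref{eq:dens}. Such functions are dense in $L^1(\lambda)$, and $\epsilon_j$ is $2$-Lipschitz on $L^1(\lambda)$. This proves the claim.

Finally, for $a\ge0$, a computation in each fiber gives
\[ \|(a\Pi_j)^{[2]}-a\Lambda_j\|\le\iint\Big|a-\int a\,d\Pi_{j,w}\Big|\,d\Pi_{j,w}\,d\bar\Pi_j(w)\le\epsilon_j(a). \]
Together with \eqref{eq:Pi}, this bounds the norm in the proposition by $3/j+\epsilon_j(a_s)+\epsilon_j(a_{s^{-1}})$.
\end{proof}

\subsection{A Lie group of reparametrizations}

We use two classical theorems.
\begin{itemize}
\item A standard Borel group that carries a nonzero finite measure, quasi-invariant under right translations, has a second countable locally compact group topology with the same Borel sets \cite[Section 7]{Mackey}.
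\item A locally compact group with no nontrivial compact subgroup is a Lie group. This follows from the Gleason--Yamabe theorem \cite{MZ}.
\end{itemize}

\begin{proposition}\label{prop:lie}
There are a connected Lie group $K^0$, continuously embedded in $\D$, and an element $\phi\in\E$ such that $\lambda(\phi K^0)>0$.
\end{proposition}
\begin{proof}
Let $\beta=\sum_gc_g\,g\lambda$, where $c_g>0$ and $\sum_g c_g=1$. This measure is quasi-invariant and ergodic under $G$. So is each right translate $\beta k$, for $k\in\D$. Hence $\beta k$ and $\beta$ are either equivalent or mutually singular. Define
\[ K=\{k\in\D:\beta k\sim\beta\}=\{k\in\D:\|\beta k-\beta\|<2\}. \]
This is a subgroup. It is Borel because the norm is lower semicontinuous in $k$.

Put $\varepsilon=1/10$. Let $(\phi,\phi')$ have law $\Lambda_j$, and let $k=\phi^\dagger\phi'\in Z$. Let $\theta_\phi$ be the conditional law of $k$ given $\phi$, and let $\theta$ be the law of $k$. Since $k$ is invariant under the diagonal action,
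\[ \int\|\theta_{s\phi}-\theta_\phi\|\,d\lambda^s\le\|s(a_s\Lambda_j)-a_{s^{-1}}\Lambda_j\|. \]
Apply \eqref{eq:P} to $\phi\mapsto\theta_\phi$. For large $j$, we find that the law of $(\phi,k)$ is within $\varepsilon$ of $\lambda\otimes\theta$.

We next show that $k$ is usually a homeomorphism. If $k$ takes a value $q$ on a whole interval, then so does $\phi^\dagger$, and $\phi$ jumps at $q$. By Lemma \ref{lem:nojump}, the pairs $(\phi,k)$ with this property form a null set for $\lambda\otimes\theta$. So $k$ is strictly increasing with probability at least $1-\varepsilon$. In that case $\phi'=\phi k$, because $k(q)$ is a continuity point of $\phi$ for all but countably many $q$. By symmetry, the same holds for $k'=(\phi')^\dagger\phi$. When both are strictly increasing, $kk'=\mathrm{id}$ off a countable set. Then $k$ has dense image, so $k\in\D$. Thus the symmetric event $\{\phi'\in\phi\D\}$ has probability at least $1-2\varepsilon$.

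Let $\Theta$ be the law of $(\phi,k)$ restricted to this event, and let $\theta'=\theta|_\D$. Then $\|\Theta-\lambda\otimes\theta'\|\le3\varepsilon$. By symmetry, $\Theta$ is invariant under $\iota(\phi,k)=(\phi k,k^{-1})$. Hence
\[ \|\iota(\lambda\otimes\theta')-\lambda\otimes\theta'\|\le6\varepsilon. \]
These two measures are mutually singular over $\D\setminus K$, because $\lambda k\perp\lambda$ for $k\notin K$. So $\theta'(\D\setminus K)\le3\varepsilon$, and $\Theta(\E\times K)\ge1-8\varepsilon>0$. Since $\Lambda_j\ll\lambda\otimes\lambda$, Fubini's theorem gives $\phi\in\E$ with $\lambda(\phi K)>0$.

Pull back $\beta$ along the injection $k\mapsto\phi k$. The result is a nonzero finite measure on $K$, quasi-invariant under right translations. So $K$ is a second countable locally compact group. Its inclusion in $\D$ is a Borel homomorphism of Polish groups, hence continuous. A compact subgroup of $\D$ fixes the largest point of each of its orbits, so it is trivial. Therefore $K$ is a Lie group with countably many components. After replacing $\phi$ by some $\phi k$, the identity component $K^0$ satisfies $\lambda(\phi K^0)>0$.
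\end{proof}

\begin{theorem}\label{thm:order}
Every countable left-orderable group is expander-free. So is every countable group of homeomorphisms of the circle.
\end{theorem}
\begin{proof}
A countable left-orderable group $G$ embeds in $\D$ \cite{Ghys}. Suppose that $m_n$ are $(S,C)$-expanding measures on $G$ whose largest atoms tend to zero. We use the notation above, and pass to subsequences freely.

Let $E=\phi K^0$. Its translates under $G$ are orbits of $K^0$, so they are disjoint or equal. Let $H$ be the stabilizer of $E$. The formula $g\phi=\phi\rho(g)$ defines a homomorphism $\rho\colon H\to K^0$, with kernel $H_0=\{g:g\phi=\phi\}$. The quotient $H/H_0$ is expander-free by Proposition \ref{prop:perm}.

Lemma \ref{lem:limit} gives cosets $Hy_n$ with $(m_n|_{Hy_n})h_n\to\lambda|_E$. Lemma \ref{lem:coset} gives cosets $H_0y_n'\subset Hy_n$ whose masses are bounded below. So $(m_n|_{H_0y'_n})h_n$ converges to a nonzero measure $\lambda'\le\lambda|_E$.

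The map $\Phi(\psi)=\phi^\dagger\psi$ from $Z$ to $Z$ is continuous and $H_0$-invariant. It is thus constant on each set $H_0y_n'h_n$, and so $\Phi_*\lambda'$ is supported at a single point. But $\Phi(\phi k)=k$, so $\Phi$ is injective on $E$. It follows that $\lambda$ has an atom $\psi$.

By Lemma \ref{lem:nojump}, $\psi$ is strictly increasing and has no jumps. So $\psi\in\D$, and its stabilizer in $G$ is trivial. Apply Lemma \ref{lem:limit}(2) to the set $\{\psi\}$. We obtain points $y_n\in G$ with $m_n(y_n)\to\lambda(\{\psi\})>0$. This is a contradiction.

Now let $G$ be a group of homeomorphisms of $\R/\mathbb Z$. By Proposition \ref{prop:perm}, we may assume that it preserves orientation. The group $\widetilde G$ of all lifts to $\R$ embeds in $\D$, so it is expander-free. Let $\pi(x)$ be the lift of $x$ that sends $0$ into $[0,1)$. Then $\pi$ is injective, and $\pi(sx)$ differs from $\pi(s)\pi(x)$ by a translation by $0$ or $-1$. Lemma \ref{lem:basic}(2) shows that $G$ is expander-free.
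\end{proof}

\section{Split injectivity of the assembly map}\label{sec:K}

In this section, $G$ is an infinite expander-free group. We construct an asymptotically invariant Bott map with values in a union of proper algebras.

Fix a proper right-invariant metric $d$ on $G$. Equivariance now refers to right translations. Let $\R[G]$ be the space of finitely supported real functions, with the $\ell^1$ norm $|\cdot|_1$. For $\zeta\in\R[G]$, we write $\zeta(A)=\sum_{x\in A}\zeta(x)$ and $\zeta(h)=\sum_x\zeta(x)h(x)$. The Rips complex $P_t\subset\R[G]$ consists of the probability measures whose support has diameter at most $t$.

\subsection{A family of seminorms}

\begin{proposition}\label{prop:semi}
There are seminorms $\|\cdot\|_{t,\eta}$ on $\R[G]$, indexed by $t\ge1$ and $\eta\in\R[G]$, and a continuous nondecreasing function $D(t)$, with the following properties.
\begin{enumerate}
\item[(1)] Each seminorm is given by a positive semidefinite matrix with entries in $[0,1]$. In particular, $\|\zeta\|_{t,\eta}\le|\zeta|_1$. The matrix is equivariant in $\eta$, and continuous in $(t,\eta)$ uniformly over its entries.
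\item[(2)] If $d(x,y)\le2t$, then $\|\delta_x-\delta_y\|_{t,\eta}\le\sigma(t):=10^{-3}/t$.
\item[(3)] The set $\{y:\|\eta-\delta_y\|_{t,\eta}<1/20\}$ has diameter at most $D(t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix an integer $n\ge1$. Let $S$ be the ball of radius $2n+2$, and put $\varepsilon=\sigma(n+1)^2$ and $a=1/200$. Let $\mathcal M$ be the compact convex set of laws $\pi$ of random subsets $A\subset G$ for which each edge lies in $\partial A$ with probability at most $\varepsilon$. For $\pi\in\mathcal M$, put
\[ \|\zeta\|_\pi^2=\int\zeta(A)^2\,d\pi(A). \]

\emph{Step 1.} There is $R$ with the following property. If a probability measure $p$ satisfies $\int p(A)p(G\setminus A)\,d\pi\le a$ for all $\pi\in\mathcal M$, then $p$ gives mass at least $0.9$ to a set of diameter at most $R$.

Let $\pi$ be the law of an arbitrary random subset. Let $c(\pi)$ be the supremum over edges of the probability of lying in $\partial A$. Mixing $\pi$ with the point mass at $\varnothing$ shows that
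\[ \int p(A)p(G\setminus A)\,d\pi\le a+(a/\varepsilon)\,c(\pi). \]
By the minimax theorem, there is a measure $\nu$ on edges, of mass $a/\varepsilon$, such that $p(A)p(G\setminus A)\le\nu(\partial A)+2a$ for all $A$. Lemma \ref{lem:prune} gives a set $Y$ with $p(Y)\ge0.92$ and an expanding measure $m\ge p|_Y/(1+2a/\varepsilon)$. Its constants do not depend on $p$. Since $G$ is expander-free, $m$ has an atom of definite mass. By Lemma \ref{lem:basic}(1), a ball of bounded radius about this atom contains all but $0.02$ of the mass of $p|_Y$. This proves Step 1.

We choose $R=R_n$ increasing in $n$, with $R_n\ge(2n+2)/\varepsilon$. Define
\[ \rho_n(\eta,y)=\sup_h|\eta(h)-h(y)|, \]
where $h\colon G\to[0,1]$ ranges over the $1/(100R_n)$-Lipschitz functions. Then $\rho_{n+1}\le\rho_n$. The set $\{y:\rho_n(\eta,y)<1/3\}$ has diameter at most $100R_n$, because some such $h$ takes the values $0$ and $1$ at any two points that are farther apart.

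\emph{Step 2.} For every $\eta$ there is $\pi\in\mathcal M$ such that $\|\eta-\delta_y\|_\pi^2\ge a$ whenever $\rho_n(\eta,y)\ge1/4$.

Suppose not. The minimax theorem gives a probability measure $p$, supported on such points $y$, with
\[ \int\|\eta-\delta_y\|_\pi^2\,dp(y)=\|\eta-p\|_\pi^2+\int p(A)p(G\setminus A)\,d\pi<a\qquad(\pi\in\mathcal M). \]
Choose $y\in\supp p$ in the set given by Step 1. For $h$ as above, $|p(h)-h(y)|\le0.11$. If $u$ is uniform in $[0,1]$, then the law of $\{h>u\}$ belongs to $\mathcal M$. Hence $|\eta(h)-p(h)|\le\sqrt a$. So $\rho_n(\eta,y)<1/4$, a contradiction.

\emph{Step 3.} Call $\pi\in\mathcal M$ \emph{admissible} for $\eta$ if $\|\eta-\delta_y\|_\pi\ge1/20$ whenever $\rho_n(\eta,y)\ge1/3$. This is a convex condition on $\pi$. The law found in Step 2 is admissible for every vector within $\ell^1$ distance $1/50$ of $\eta$. A partition of unity therefore gives admissible laws $\pi^0_\eta$, continuous in $\eta$ for total variation. For $\eta\ne0$, the formula
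\[ \sum_g\frac{|\eta(g)|}{|\eta|_1}\,\big(\pi^0_{\eta g^{-1}}\big)g \]
defines a family that is admissible, continuous and equivariant. The point mass at the subset $G$ is invariant, and it is admissible when $|\eta|_1\le1/2$. Interpolating to it as $|\eta|_1$ decreases from $1/2$ to $1/4$, we obtain such a family $\pi^n_\eta$ for all $\eta$.

For $t\in[n,n+1]$, define $\|\cdot\|_{t,\eta}$ using the law $(n+1-t)\pi^n_\eta+(t-n)\pi^{n+1}_\eta$. Properties (1) and (2) are clear. Property (3) holds if $D\ge100R_{n+1}$ on $[n,n+1]$.
\end{proof}

\subsection{Bott maps}

Let $\mathcal H=\R e_0\oplus\ell^2(G;\R)$, with norm $|\cdot|$, and let $\mathrm{Cl}(\mathcal H)$ be its complex Clifford $C^*$-algebra. For a finite set $F\subset G$, let $O_F$ be the group of orthogonal maps of $\mathcal H$ that fix $\R[F]$ pointwise. Let $\A_F$ be the algebra of $O_F$-equivariant continuous functions $\mathcal H\to\mathrm{Cl}(\mathcal H)$ that tend to zero as $|u|\to\infty$. Restriction to $\R e_0\oplus\R[F]$ identifies $\A_F$ with $C_0(\R)\,\widehat\otimes\,C_0(\R[F],\mathrm{Cl}(\R[F]))$. The closure $\A$ of $\bigcup_F\A_F$ is the algebra of Higson, Kasparov and Trout. We forget all gradings.

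Put $b=1/100$ and $\mathcal S=C_0(-b,b)$. The inclusion $\mathcal S\subset C_0(\R)$ is a homotopy equivalence. Functional calculus defines the Bott map $\beta\colon\mathcal S\to\A$ by $\beta(f)(u)=f(u)$. By \cite{HKT,HK}, $\beta$ has a left inverse in equivariant $E$-theory. The groups $\Ktop_*$ are functorial for equivariant $E$-theory \cite{GHT,KS}. So there is a homomorphism
\begin{equation}\label{eq:dirac}
\alpha\colon\Ktop_*(G;B\otimes\A)\to\Ktop_*(G;B\otimes\mathcal S)\quad\text{with}\quad\alpha\beta_*=\mathrm{id}.
\end{equation}

We now deform $\beta$. Let $N(t)$ be a continuous nondecreasing bound for the cardinality of subsets of $G$ of diameter at most $\max(t,D(t))$. Put $\kappa=8N(t)$ and $\vartheta=b/\kappa$. For $\xi\in\ell^2(G;\R)$, define $\eta\in\R[G]$ and $\ell\colon G\to[0,\infty)$ by
\[ \eta(y)=\operatorname{sgn}(\xi(y))\max(|\xi(y)|-\vartheta,0),\qquad\ell(y)=\|\eta-\delta_y\|_{t,\eta}. \]
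By Proposition \ref{prop:semi}(3), the set $\{\ell<4b\}$ has diameter at most $D(t)$. Let $\chi(y)$ be $1$ if $\ell(y)\le3b$ and $0$ if $\ell(y)\ge4b$. Let $\omega(y)$ be $\sigma(t)$ if $\ell(y)\le2b$ and $\kappa$ if $\ell(y)\ge3b$. In between, both are affine functions of $\ell(y)$. Define a positive definite quadratic form on $\ell^2(G;\R)$ by
\[ q_{t,\xi}(\zeta)=\|\chi\zeta\|^2_{t,\eta}+|\omega\zeta|^2. \]
It is equivariant, and norm continuous in $(t,\xi)$. It differs from $\kappa^2|\zeta|^2$ only on the coordinates in $\{\ell<4b\}$.

\begin{lemma}\label{lem:near}
Let $p\in P_t$. Suppose that $q_{t,\xi}(\xi-p)\le b^2$, or that $\kappa|\xi-p|\le b$. Then $\ell\le2b$ on the $t$-neighborhood of $\supp p$. In particular, $\{\ell<4b\}$ lies in the $D(t)$-neighborhood of $\supp p$, and $\eta\ne0$.
\end{lemma}
\begin{proof}
In the first case, $|\xi(y)-p(y)|\le\vartheta$ wherever $\ell(y)\ge3b$. So the entries of the vector
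\[ (\eta-p)-\chi(\xi-p)=(\eta-\xi)+(1-\chi)(\xi-p) \]
are bounded by $2\vartheta$, and they vanish outside $\{\ell<4b\}\cup\supp p$. Its $\ell^1$ norm is at most $4\vartheta N(t)=b/2$. Hence $\|\eta-p\|_{t,\eta}\le3b/2$. In the second case, $\eta-p$ is supported in $\supp p$ with entries bounded by $2\vartheta$, so the same bound holds.

If $y$ is within distance $t$ of $\supp p$, then $\|p-\delta_y\|_{t,\eta}\le\sigma(t)\le b/2$. This proves the bound on $\ell$. If $\eta$ were zero, the nonempty bounded set $\{\ell<4b\}$ would be $G$-invariant, which is impossible.
\end{proof}

For $r\in[0,1]$ and $u=u_0e_0+\xi\in\mathcal H$, let $Q^r_{t,u}$ be the positive operator on $\mathcal H$ with
\[ |Q^r_{t,u}(\zeta_0e_0+\zeta)|^2=\kappa^2\zeta_0^2+(1-r)\,q_{t,\xi}(\zeta)+r\kappa^2|\zeta|^2. \]
For $p\in P_t$ and $f\in\mathcal S$, put
\[ v^r_{t,p}(u)=Q^r_{t,u}(u-p),\qquad\beta^r_{t,p}(f)(u)=f\big(v^r_{t,p}(u)\big). \]
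We omit $r$ from the notation when $r=0$.

\begin{proposition}\label{prop:bott}
\begin{enumerate}
\item[(1)] Each $\beta^r_{t,p}$ is a $*$-homomorphism $\mathcal S\to\A$. It is equivariant in $p$, and point-norm continuous in $(r,t,p)$.
\item[(2)] For each $t$, the equivariant family $(\beta_{t,p})_{p\in P_t}$ is homotopic to the constant family $\beta$.
\item[(3)] For $f\in\mathcal S$, we have $\|\beta_{t,p}(f)-\beta_{t,p'}(f)\|\to0$ as $t\to\infty$, uniformly over $p,p'$ in a common simplex of $P_t$.
\item[(4)] Let $I$ be the closed ideal of $\A$ generated by the images of all $\beta_{t,p}$. The assembly map with coefficients in $B\otimes I$ is an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $F$ be a finite set containing the $D(t)$-neighborhood of $\supp p$. Suppose that $|v^r_{t,p}(u)|\le b$. Then Lemma \ref{lem:near} applies. So $Q^r_{t,u}$ preserves $\R[F]$ and equals $\kappa$ on its orthogonal complement. The component of $u$ in that complement therefore has norm at most $\vartheta$.

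It follows that for $o\in O_F$, the points $u$ and $ou$ have the same $\eta$, and hence the same operator $Q$. Thus $v^r_{t,p}(ou)=o\,v^r_{t,p}(u)$. Since $f$ vanishes outside $(-b,b)$, the function $\beta^r_{t,p}(f)$ is $O_F$-equivariant. It has bounded support because $Q^r_{t,u}\ge\sigma(t)$. So it lies in $\A_F$. One set $F$ works for all nearby parameters, and continuity can then be checked on a compact subset of $\R e_0\oplus\R[F]$.

(2) We have $v^1_{t,p}(u)=\kappa(u-p)$. First move $r$ from $0$ to $1$. Then move $p$ linearly to $0$, and $\kappa$ to $1$.

(3) Fix $u$. If $v_{t,p}(u)$ and $v_{t,p'}(u)$ both have norm greater than $b$, then both functions vanish at $u$. Otherwise Lemma \ref{lem:near} gives $\chi=1$ and $\omega=\sigma(t)$ on both supports. Then
\[ |v_{t,p}(u)-v_{t,p'}(u)|^2=q_{t,\xi}(p-p')\le3\sigma(t)^2. \]
The claim follows, since $v\mapsto f(v)$ is uniformly continuous on $\mathcal H$.

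(4) For even $f$, the element $\beta_{t,p}(f)$ is scalar valued, hence central. Let $C_0(X_n)$ be the algebra generated by these elements with $t\le n$. Put $I_n=\overline{C_0(X_n)\A}$, so that $I=\overline{\bigcup_nI_n}$.

Suppose that $t'\le t\le n$ and that $\beta_{t,p}(f)\beta_{t',p'}(f')$ is nonzero at $u=u_0e_0+\xi$. Since $\eta\neq0$ for the parameter $t'$, some coordinate satisfies $|\xi(y)|>\vartheta(t')\ge\vartheta(t)$. By the proof of (1), $y$ is within distance $D(n)$ of both $\supp p$ and $\supp p'$. So each generator of $C_0(X_n)$ is orthogonal to all but finitely many translates of any other. Hence $G$ acts properly on $X_n$, and $B\otimes I_n$ is a proper algebra.

The assembly map is an isomorphism for proper algebras \cite[Theorem 13.1]{GHT}. Both of its sides commute with increasing unions of coefficient algebras \cite{CE}.
\end{proof}

\subsection{The splitting}

\begin{proposition}\label{prop:split}
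If $G$ is expander-free, then $\mu\colon\Ktop_*(G;B)\to K_*(B\rtimes_rG)$ is split injective for every separable $G$-$C^*$-algebra $B$.
\end{proposition}
\begin{proof}
For finite $G$, the map $\mu$ is an isomorphism, so we assume that $G$ is infinite. By suspension, it suffices to split the assembly map for $B\otimes\mathcal S$. For $T\ge1$, define
\[ \mathcal T_T=\big\{(f,\varphi)\in\mathcal S\oplus C_b([T,\infty),I):\ \|\varphi(t)-\beta_{t,\delta_e}(f)\|\to0\big\}. \]
By Proposition \ref{prop:bott}(3), this is a separable $G$-algebra. The projection $\mathrm{pr}\colon\mathcal T_T\to\mathcal S$ is surjective, and its kernel $C_0([T,\infty),I)$ is equivariantly contractible.

This extension remains exact after applying $(B\otimes\,\cdot\,)\rtimes_rG$. Indeed, in the multiplier algebra of $(B\otimes I)\rtimes_rG$, the image of $\beta_{t,\delta_e}$ commutes asymptotically with the canonical image of $B\rtimes_rG$. As $\mathcal S$ is nuclear, together they define an asymptotic morphism on $(B\rtimes_rG)\otimes\mathcal S$. Hence
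\[ \limsup_{t\to\infty}\|\mathrm{ev}_t(x)\|\le\|\mathrm{pr}(x)\|\qquad\text{for }x\in(B\otimes\mathcal T_T)\rtimes_rG, \]
which gives exactness. So $\mathrm{pr}_*$ is an isomorphism on the $K$-theory of these crossed products.

Let $\iota\colon I\to\A$ be the inclusion, and let $\mu_I$ be the assembly map for $B\otimes I$. Define
\[ \mathsf s=\alpha\circ\iota_*\circ\mu_I^{-1}\circ(\mathrm{ev}_T)_*\circ\mathrm{pr}_*^{-1}\colon\ K_*((B\otimes\mathcal S)\rtimes_rG)\to\Ktop_*(G;B\otimes\mathcal S). \]
This map does not depend on $T$, since the evaluations on $\mathcal T_1$ are homotopic.

Let $y\in\Ktop_*(G;B\otimes\mathcal S)$. For some $T$, we can write $y=y_0\otimes\mathsf u$, where $y_0\in KK^G_*(C_0(P_T),B)$ and $\mathsf u$ generates $K_1(\mathcal S)$. Let $\psi=(\psi_p\colon\mathcal S\to B')_{p\in P_T}$ be an equivariant continuous family of $*$-homomorphisms. It defines an equivariant map $C_0(P_T)\otimes\mathcal S\to C_0(P_T)\otimes B'$. Taking the Kasparov product of $1\otimes\mathsf u$, this map, and $y_0\otimes1_{B'}$, we obtain a class
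\[ y\cap\psi\in\Ktop_*(G;B\otimes B'). \]
This class is natural in $B'$ and homotopy invariant in $\psi$. It equals $\psi_*y$ when the family is constant.

Apply this to the family $\psi_p(f)=(f,(\beta_{t,p}(f))_{t\ge T})$. By Proposition \ref{prop:bott}(1) and (3), it is continuous and takes values in $\mathcal T_T$. We have $\mathrm{pr}_*(y\cap\psi)=y$. By Proposition \ref{prop:bott}(2), we also have $\iota_*(\mathrm{ev}_T)_*(y\cap\psi)=\beta_*y$. Naturality of the assembly map and \eqref{eq:dirac} now give $\mathsf s(\mu(y))=\alpha\beta_*y=y$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $G$ be a countable group of one of the following kinds:
\begin{enumerate}
\item[(1)] a left-orderable group;
\item[(2)] a group of homeomorphisms of the circle;
\item[(3)] a group of PL homeomorphisms of a compact polyhedron.
\end{enumerate}
More generally, let $G$ be obtained by finitely many extensions from such groups and from groups that embed coarsely into Hilbert space. Then for every separable $G$-$C^*$-algebra $B$, the assembly map $\mu\colon\Ktop_*(G;B)\to K_*(B\rtimes_rG)$ is split injective. So is the assembly map for the maximal crossed product.
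\end{theorem}
\begin{proof}
The group $G$ is expander-free by Theorems \ref{thm:pl} and \ref{thm:order} and Proposition \ref{prop:perm}. So Proposition \ref{prop:split} applies. The last assertion holds because the reduced assembly map factors through the maximal one.
\end{proof}

\begin{remark}
Theorems \ref{thm:pl} and \ref{thm:order} do not extend to arbitrary homeomorphisms in high dimensions. There are closed aspherical manifolds $M$ whose fundamental groups coarsely contain expanders \cite{Sapir,Osajda}. Such a group acts properly on $\widetilde M\times\R^2$, which is a Euclidean space. It therefore acts faithfully by homeomorphisms on a sphere. By Theorem \ref{thm:pl}, it has no faithful PL action on any compact polyhedron.
\end{remark}

\section{Non-rigidity of topological manifolds}\label{sec:nonrig}

In this section we combine Theorem \ref{thm:main} with the additivity of the higher rho invariant.

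Let $\mathcal S^{TOP}(X)$ be the structure group of a closed oriented topological manifold $X$. Following \cite[Section 8]{WXY}, let $\widetilde{\mathcal S}^{TOP}_{alg}(X)$ be its group of coinvariants under the additive action of the orientation-preserving self-homotopy equivalences of $X$. Let $N_{\mathrm{fin}}(\Gamma)$ be the number of integers $d>1$ that occur as orders of elements of $\Gamma$.

\begin{theorem}
Let $X$ be a closed connected oriented topological manifold of dimension $n\ge5$. Suppose that $\Gamma=\pi_1X$ is one of the groups in Theorem \ref{thm:main}.
\begin{enumerate}
\item[(1)] If $\bigoplus_{k\in\mathbb Z}H_{n+1+4k}(\Gamma;\mathbb C)$ is infinite dimensional, then $\mathcal S^{TOP}(X)$ is not finitely generated.
\item[(2)] If $n\equiv3\pmod4$, then the free rank of $\widetilde{\mathcal S}^{TOP}_{alg}(X)$ is at least $N_{\mathrm{fin}}(\Gamma)$.
\end{enumerate}
\end{theorem}
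\begin{proof}
Statement (1) is proved in \cite[Section 7]{WXY} for every group whose Baum--Connes assembly map is split injective.

Statement (2) is proved in \cite[Section 8]{WXY} under an embedding hypothesis. That hypothesis is used only to obtain the following property of each semidirect product $G=\Gamma\rtimes F_m$ with a finitely generated free group. Let $g_1,\dots,g_l\in G$ be nontrivial elements of distinct finite orders, and let $p_i$ be the averaging projection of $\langle g_i\rangle$. Then the classes $[p_i]\in K_0(C^*_{\max}(G))$ are linearly independent modulo the image of $K_0^G(EG)$.

Theorem \ref{thm:main} applies to $G$, so it suffices to check this property in $\Ktop_0(G;\mathbb C)$. We use the Chern character of \cite{BC}. For each element $g\ne e$ of finite order, its degree zero component at $g$ is a homomorphism $\Ktop_0(G;\mathbb C)\to\mathbb C$. This homomorphism vanishes on the image of $K_0^G(EG)$. Its value on $[p_i]$ is the proportion of elements of $\langle g_i\rangle$ that are conjugate to $g$.

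List the $g_i$ by increasing order, and take $g=g_1,\dots,g_l$. The resulting matrix is triangular with nonzero diagonal entries. Hence the classes $[p_i]$ are independent modulo the image of $K_0^G(EG)$, as required.
\end{proof}

\end{document}
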